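\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{df}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\dv}{div}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\noi}{\noindent}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
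\newcommand{\bQ}{\mathbb Q}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fX}{\mathfrak X}
\newcommand{\wR}{\widetilde R}
\newcommand{\oR}{\overline R}
\newcommand{\vep}{\varepsilon}

\begin{document}

\title{On the non-vanishing of Scholze's mod $p$ Jacquet--Langlands functor for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a $p$-adic field and let $D$ be the central division algebra over $F$ of invariant $1/n$. Scholze has attached to every admissible smooth mod $p$ representation $\pi$ of $\GL_n(F)$ admissible representations $\cS^i(\pi)$ of $D^\times$. We prove, for arbitrary $n$ and $F$, that they are not all zero if $\pi$ contains a generic Serre weight. This applies in particular to supersingular representations. The proof is local. It rests on a formula that expresses the cohomology of $\cO_D^\times$ with coefficients in Scholze's functor, twisted by a generic character, through the logarithmic de Rham cohomology of a Deligne--Lusztig variety.
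\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

This paper is concerned with the mod $p$ cohomology of the Lubin--Tate tower. Let $F$ be a finite extension of $\bQ_p$ with ramification index $e$ and residue field $\bF_q$, and let $C$ be a completed algebraic closure of $F$. Fix $n\ge 2$, put $G=\GL_n(F)$ and $K=\GL_n(\cO_F)$, and let $D$ be the central division algebra over $F$ of invariant $1/n$. Our coefficient field is a finite field $E$ into which $\bF_q$ embeds.

The Gross--Hopkins period map makes the Lubin--Tate space of infinite level a $G$-torsor over $\bP^{n-1}_C$. A smooth $E$-representation $\pi$ of $G$ therefore descends to an \'etale sheaf $\cF_\pi$ on $\bP^{n-1}_C$. Scholze \cite{scholze} proved that for admissible $\pi$ the groups
\[
\cS^i(\pi)\,=\,H^i(\bP^{n-1}_C,\cF_\pi)
\]
are admissible representations of $D^\times$ with a commuting action of the Galois group of $F$. They are the candidates for a mod $p$ Jacquet--Langlands correspondence. A basic open problem is to show that they do not all vanish.

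The known non-vanishing results rely on global methods. They concern representations that come from automorphic forms (see \cite{scholze} for $n=2$ and \cite{liuqian} for general $n$), or else the group $\GL_2(\bQ_p)$, which was treated by Pa\v{s}k\=unas \cite{paskunas}, Hu and Wang \cite{huwang}, Dospinescu, Pa\v{s}k\=unas and Schraen \cite{dps}, and Hansen and Mann \cite{hansenmann}. For principal series of $\GL_2(F)$ non-vanishing is conjectured in (\cite{hansenmann}, \S 1.4). Local methods have produced a duality theorem and several vanishing theorems (\cite{ludwig}, \cite{johanssonludwig}, \cite{hansenmann}, \cite{yi}). For $n\ge 3$ we know of no earlier result that decides the question for a given supersingular or principal series representation.

We solve the problem under a genericity condition on a single Serre weight of $\pi$. Recall that a Serre weight $\sigma$ is an irreducible $E$-representation of $\GL_n(\bF_q)$, inflated to $K$. Once an embedding $\bF_q\to E$ is chosen, $\sigma$ is the restriction of a simple algebraic representation $L(\lambda)$ with $0\le\lambda_i-\lambda_{i+1}\le q-1$. Throughout we put
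\[
N\,=\,e\,n(n+1).
\]
We call $\sigma$ {\it generic} if for at least one embedding we have
\begin{equation}
\label{generic}
\lambda_i-\lambda_j+j-i\,\not\equiv\, a \pmod p\qquad\mbox{for all $i<j$ and all integers $a$ with $|a|<N$.}
\end{equation}
If $q=p^f$ then the proportion of weights that are not generic is at most $(n^2N/p)^f$ (Remark \ref{remark:density}). Our results are as follows.
\medskip

\noi {\bf Non-vanishing.} {\it If an admissible representation $\pi$ of $G$ contains a generic Serre weight $\sigma$, then $\cS^i(\pi)\ne 0$ for some $i\le n-1$.} More precisely, there is a character $\theta:\cO_D^\times\to\overline{\bF}_p^\times$, depending only on $\sigma$, such that
\begin{equation}
\label{intro1}
\dim\Hom_K(\sigma,\pi)\,\le\,\sum_{i=0}^{n-1}\dim H^{n-1-i}(\cO_D^\times,\cS^i(\pi)\otimes\theta)
\end{equation}
for every admissible $\pi$ (Theorem \ref{theorem:main}). No assumption is made on the length or the Gelfand--Kirillov dimension of $\pi$, and $\pi$ need not be of global origin.
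\medskip

\noi {\bf Comparison with de Rham cohomology.} Let $H^j(\pi,\theta)$ be the hypercohomology of $\cO_D^\times$ with coefficients in $R\Gamma(\bP^{n-1}_C,\cF_\pi)\otimes\theta$. We represent $\theta$ by an equivariant line bundle $\cN$ with logarithmic connection on the semistable model of Drinfeld's symmetric space. Such a bundle has $n$ rational exponents, one for each type of vertex of the Bruhat--Tits building. Suppose that they are close together as real numbers and far apart modulo $p$. Then we show
\begin{equation}
\label{intro2}
\dim H^j(\pi,\theta)\,=\,\sum_{i=0}^{n-1}\dim H^j\big(K_i,\pi\otimes R\Gamma_{\dR}(Y_i,\cN)\big)
\end{equation}
for all $j$ and all admissible $\pi$ (Theorem \ref{theorem:comparison}). Here the $Y_i$ are the components of the special fibre that belong to the vertices of a chamber, and the $K_i$ are their stabilizers, which are conjugate to $K$.
\medskip

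\noi {\bf Serre weights in de Rham cohomology.} Each $Y_i$ is a compactified Deligne--Lusztig variety. For a generic Serre weight we find a bundle $\cN$ as above such that the weight embeds into $H^{n-1}_{\dR}(Y_0,\cN)$ by means of explicit logarithmic forms (Prop.\ \ref{prop:forms}). Together with \eqref{intro2} this gives \eqref{intro1}.
\medskip

Two questions remain open. We say nothing about representations all of whose Serre weights are non-generic; in particular the results are empty unless $p$ is large compared with $e$ and $n$. Also, for $n\ge 3$ we do not show that the non-vanishing occurs exactly in degree $n-1$.

The proof of \eqref{intro2} passes through logarithmic crystalline cohomology over $\overline{\bF}_p[u]/(u^N)$. This agrees with \'etale cohomology up to a power of $u$ which is smaller than $u^N$. The local computation that shows this follows the method of Faltings \cite{faltings}, in the form given in \cite{bms} and \cite{ck}. The Gauss--Manin connection then forces the crystalline cohomology to be free, so that the error cannot change its rank. Thus genericity takes over the role that bounds on the Hodge--Tate weights play in the torsion comparison theorems of \cite{fontainemessing} and \cite{caruso}. A comparison of \'etale and de Rham cohomology with Serre weight coefficients has been proposed for Shimura varieties by Ortiz \cite{ortiz}.

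The geometry of the first Drinfeld covering that we use is due to Teitelbaum \cite{teitelbaum} and Wang \cite{wang}; its de Rham cohomology was studied by Pan \cite{pan} and Junger \cite{junger}. Logarithmic de Rham complexes on Deligne--Lusztig varieties were considered by Gro\ss e-Kl\"onne \cite{grossekloenne}. The realization of Serre weights by products of Moore determinants is known from modular invariant theory \cite{minhtri}, and our residue argument is modelled on the formula of Cho and Matsumoto \cite{chomatsumoto} for intersection numbers of twisted logarithmic forms.

The sections are arranged as follows. Section \ref{section:dl} takes place over a finite field and contains the construction of the logarithmic forms. In section \ref{section:kummer} we recall the facts about the two towers that we need, introduce the bundles $\cN$ and decompose their de Rham cohomology. In section \ref{section:crys} we prove \eqref{intro2}, and in section \ref{section:application} we deduce the non-vanishing theorem. The appendix contains two lemmas of linear algebra.

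\section{Logarithmic forms on a Deligne--Lusztig variety}
\label{section:dl}

\subsection{Notation and preliminaries}

We put $d=n-1$ and $m=q^n-1$, and we let $k$ be an algebraic closure of $\bF_q$. For an integer $a$ we set $[a]=(q^a-1)/(q-1)$ if $a>0$ and $[a]=0$ otherwise. Note that $[a]\equiv 1\pmod p$ for $a>0$.

Let $V$ be an $n$-dimensional $\bF_q$-vector space. Its elements are linear forms on the projective space $\Proj\Sym V_k$. Let $Y^\circ$ be the complement of the $\bF_q$-rational hyperplanes. Let $Y$ be obtained by blowing up the strict transforms of all rational linear subspaces, in order of increasing dimension (see \cite{ito}). Then $B=Y\setminus Y^\circ$ is a divisor with strict normal crossings. It has one component $B_W$ for each subspace $0\ne W\subsetneq V$, lying over the zero locus of $W$. A set of components has a common point if and only if the subspaces form a flag. The divisors
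\[
B_j\,=\,\sum_{\dim W=j}B_W\qquad(1\le j\le d)
\]
are smooth. For $J\subseteq\{1,\ldots,d\}$ put $B_J=\bigcap_{j\in J}B_j$. For $J=\{1,\ldots,d\}$ this is a finite set, indexed by the complete flags in $V$; we call its elements {\it flag points}.

Write $\cO(1)$ for the pull-back to $Y$ of the hyperplane bundle, and $\omega=\Omega^d_Y(\log B)$. The description of $Y$ as a blow-up gives
\begin{equation}
\label{divisors}
\dv(x)=\sum_{W\ni x}B_W\quad(0\ne x\in V),\qquad\omega\,\cong\,\cO(-n)\Big(\sum_j jB_j\Big).
\end{equation}
For a subspace $U\subseteq V$ with basis $x_1,\ldots,x_i$ consider the Moore determinant $\Delta_U=\det(x_a^{q^{b-1}})_{1\le a,b\le i}$. It is alternating and $\bF_q$-multilinear in the $x_a$. Up to a non-zero constant it is the product of generators of the $[i]$ lines in $U$. So it is a section of $\cO([i])$ with
\begin{equation}
\label{moore}
\dv(\Delta_U)\,=\,\sum_W\,[\dim(U\cap W)]\,B_W.
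\end{equation}
In particular $\cO([n])\cong\cO(\sum_j[j]B_j)$.

The group $\Pic(Y)$ is free on $\cO(1)$ and the $B_W$ with $\dim W\ge 2$. Hence $B_1,\ldots,B_d$ are linearly independent in it. We call a line bundle {\it standard} if it has the form $\cO(b_0)(\sum_jb_jB_j)$ with integers $b_0,\ldots,b_d$. Its class in $\Pic(Y)\otimes\bQ$ is $\sum_js_jB_j$, where
\[
s_j\,=\,b_0\,[j]/[n]+b_j\,\in\,\bZ_{(p)}.
\]
We refer to the $s_j$ as its {\it slopes}. They determine the bundle up to isomorphism.

\subsection{The line bundle attached to a weight}

For $1\le i\le d$ consider the $\GL(V)$-equivariant line bundle
\[
\cL_i\,=\,\cO([i])\Big(-\sum_j[i+j-n]B_j\Big).
\]
By \eqref{moore}, $\Delta_U$ is a section of $\cL_i$ if $\dim U=i$. As such it is non-zero at a flag point if and only if $U$ is in general position with respect to all members of the flag.

Let $\lambda\in\bZ^n$ be such that the numbers $a_i=\lambda_i-\lambda_{i+1}$ satisfy $0\le a_i\le q-1$. We define the equivariant line bundle
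\[
\cE_\lambda\,=\,\omega^{-1}\otimes{\det}^{\lambda_n}\otimes\bigotimes_{i=1}^d\cL_i^{a_i}.
\]

\begin{lemma}
\label{lemma:slopes}
(a) The line bundles $\bigotimes_i\cL_i^{q-1}$ and $\omega$ are isomorphic.
\medskip

\noi (b) The slopes of $\cE_\lambda$ satisfy $-j\le s_j\le 0$ and $s_j\equiv\lambda_1-\lambda_{n-j+1}+n-j\pmod p$.
\end{lemma}

\begin{proof}
The slopes of $\cL_i$ are $c_{ij}=[i][j]/[n]-[i+j-n]$. They are non-negative, because for $i+j>n$ we have
\[
(q^i-1)(q^j-1)-(q^n-1)(q^{i+j-n}-1)\,=\,q^{i+j-n}(q^{n-i}-1)(q^{n-j}-1).
\]
Modulo $p$ we have $c_{ij}\equiv 1$ if $i+j\le n$ and $c_{ij}\equiv 0$ otherwise. Moreover
\[
(q-1)\sum_{i=1}^dc_{ij}\,=\,([n]-n)\frac{[j]}{[n]}-([j]-j)\,=\,j-n\frac{[j]}{[n]}.
\]
By \eqref{divisors} this is the $j$-th slope of $\omega$, which proves (a). It follows that $s_j=-\sum_i(q-1-a_i)c_{ij}$. Hence $-j\le s_j\le 0$ and $s_j\equiv\sum_{i\le n-j}(a_i+1)$.
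\end{proof}

\subsection{Serre weights in de Rham cohomology}

If $\cE$ is a line bundle on $Y$ with an integrable connection having logarithmic poles along $B$, we put $R\Gamma_{\dR}(Y,\cE)=R\Gamma(Y,\Omega_Y^\bullet(\log B)\otimes\cE)$. Let $L(\lambda)$ be the simple representation of $\GL(V_k)$ of highest weight $\lambda$. By Steinberg's theorem it is irreducible under $\GL(V)$.

\begin{prop}
\label{prop:forms}
Suppose that $\cE_\lambda$ carries a $\GL(V)$-invariant integrable logarithmic connection whose residue along $B_j$ is a constant $r_j\ne 0$ for every $j$. Then there is a $\GL(V)$-equivariant map $L(\lambda)\to H^0(Y,\omega\otimes\cE_\lambda)$ whose composite with $H^0(Y,\omega\otimes\cE_\lambda)\to H^d_{\dR}(Y,\cE_\lambda)$ is injective.
\end{prop}

The proof uses the following criterion. For a logarithmic $j$-form $\alpha$ with values in $\cE$ and $|J|=j$, let $\Res_J\alpha\in\cE|_{B_J}$ be its iterated residue.

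\begin{lemma}
\label{lemma:residue}
Let $\cE$ be a line bundle with an integrable logarithmic connection whose residues along the $B_j$ are constants $r_j\ne 0$. Let $\alpha\in H^0(Y,\omega\otimes\cE)$ and $\beta\in H^0(Y,\omega\otimes\cE^{-1})$. If there is exactly one flag point at which both $\alpha$ and $\beta$ are non-zero, then the class of $\alpha$ in $H^d_{\dR}(Y,\cE)$ is non-zero.
\end{lemma}

\begin{proof}
Let $\mathcal K^\bullet$ be the tensor product of the complexes $[\cO_Y\to\cO_{B_j}]$. Thus $\mathcal K^j=\bigoplus_{|J|=j}\cO_{B_J}$, and $\mathcal K^\bullet$ is a resolution of $\cO(-B)$. For a local section $\gamma$ of $\Omega^{j-1}_Y(\log B)\otimes\cE$ and $|J|=j$, a computation in local coordinates gives
\[
\Res_J(\nabla\gamma)\,=\,\sum_{i\in J}\pm\,r_i\,\Res_{J\setminus\{i\}}(\gamma)|_{B_J},
\]
with the signs of the differential of $\mathcal K^\bullet$. So the maps $(\prod_{i\in J}r_i)^{-1}\Res_J$ define a morphism of complexes $\Omega^\bullet_Y(\log B)\otimes\cE\to\mathcal K^\bullet\otimes\cE$. We compose it with the morphism $\mathcal K^\bullet\otimes\cE\to\mathcal K^\bullet\otimes\omega$ given by $\beta$ and obtain a map
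\[
H^d_{\dR}(Y,\cE)\lra H^d(Y,\mathcal K^\bullet\otimes\omega)=H^d(Y,\Omega^d_Y).
\]
It sends the class of $\alpha$ to the class of a section of $\mathcal K^d\otimes\omega$ which is non-zero at a single flag point $y$. The morphism $\omega|_y[-d]\to\mathcal K^\bullet\otimes\omega\simeq\Omega_Y^d$ is the class of the Koszul resolution of $y$, so it generates $\Ext^d(k(y),\Omega^d_Y)$. The map $\Ext^d(k(y),\Omega_Y^d)\to H^d(Y,\Omega_Y^d)$ is Serre dual to $H^0(Y,\cO_Y)\to k(y)$ and is therefore bijective. Hence the image of $\alpha$ is non-zero.
\end{proof}

\begin{proof}[Proof of Prop.\ \ref{prop:forms}]
Choose a basis $x_1,\ldots,x_n$ of $V$ and put $U_i=\langle x_1,\ldots,x_i\rangle$. The Moore determinants define a $\GL(V)$-equivariant map
\[
{\det}^{\lambda_n}\otimes\bigotimes_i\Sym^{a_i}\big(\textstyle\bigwedge^iV_k\big)\lra H^0(Y,\omega\otimes\cE_\lambda).
\]
They are the flag minors of the matrix $(x_a^{q^{b-1}})$, so they satisfy the Pl\"ucker relations. Hence the map factors through the image of its source in the space of sections of the line bundle of weight $\lambda$ on the flag variety. In that space the highest weight vector generates $L(\lambda)$ (\cite{jantzen}, II.2). We obtain an equivariant map $L(\lambda)\to H^0(Y,\omega\otimes\cE_\lambda)$ whose image contains
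\[
\alpha\,=\,\prod_i\Delta_{U_i}^{a_i}.
\]
Since $L(\lambda)$ is irreducible, it suffices to show that the class of $\alpha$ is non-zero.

By \eqref{divisors} the form $\eta=\bigwedge_{a<n}d\log(x_a/x_n)$ is a section of $\omega$ with divisor
\[
\sum_W\big(\dim W-\#\{a\mid x_a\in W\}\big)B_W.
\]
So it is non-zero at a flag point if and only if all members of the flag are spanned by basis vectors. By Lemma \ref{lemma:slopes} (a) we may view
\[
\beta\,=\,\eta\cdot\prod_i\Delta_{U_i}^{q-1-a_i}
\]
as a section of $\omega\otimes\cE_\lambda^{-1}$. The product $\alpha\beta=\eta\prod_i\Delta_{U_i}^{q-1}$ is non-zero precisely at those coordinate flags which are in general position with respect to all $U_i$. There is one such flag, namely $\langle x_n\rangle\subset\langle x_n,x_{n-1}\rangle\subset\cdots$. Now apply Lemma \ref{lemma:residue}.
\end{proof}

\section{Kummer bundles on Drinfeld's formal scheme}
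\label{section:kummer}

\subsection{The two towers}
\label{subsection:towers}

Let $\breve F\subset C$ be the completed maximal unramified extension of $F$, with ring of integers $\breve\cO$. From now on $k$ is its residue field. We fix a uniformizer $\varpi$ of $F$ and an embedding $E\subset k$, and tensor products with $\pi$ are taken over $E$. Put $G^0=\{g\in G\mid\det g\in\cO_F^\times\}$. Cohomology of diamonds and v-stacks is taken in the v-topology. It agrees with \'etale cohomology for \'etale sheaves, and it does so up to almost isomorphism for their tensor products with $\cO^+/p$ (see \cite{diamonds}, \S\S 8 and 14). We use the following known results.
\medskip

\noi (I) {\it Finiteness} (\cite{scholze}, Thms.\ 1.1 and 3.2). If $\pi$ is admissible, then $\cS^i(\pi)$ is an admissible representation of $D^\times$, and
\[
\cS^i(\pi)\otimes_{\bF_p}\cO_C/p\lra H^i(\bP^d_C,\cF_\pi\otimes_{\bF_p}\cO^+/p)
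\]
is an almost isomorphism.
\medskip

\noi (II) {\it The isomorphism between the towers} (Faltings and Fargues; see \cite{fargues}, \cite{scholzeweinstein}). Let $\Omega$ be Drinfeld's symmetric space of dimension $d$ over $\breve F$. The height zero part of the Lubin--Tate space of infinite level over $C$ has commuting actions of $G^0$ and $\cO_D^\times$. It is a $G^0$-torsor over $\bP_C^d$ and an $\cO_D^\times$-torsor over $\Omega_C$. Thus we have a v-stack
\[
\cZ\,=\,[\bP^d_C/\cO_D^\times]\,=\,[\Omega_C/G^0].
\]
The sheaf $\cF_\pi$ descends to $\cZ$. In the second presentation it is the constant sheaf $\pi$ with its $G^0$-action.
\medskip

\noi (III) {\it The semistable model} (\cite{drinfeld}; see also \cite{ito}). The space $\Omega$ has a strictly semistable formal model $\fX$ over $\breve\cO$ with a continuous action of $G$. The dual complex of its special fibre $X$ is the Bruhat--Tits building. The group $G^0$ acts transitively on the chambers and has $n$ orbits on the vertices. We write $X=X_0+\cdots+X_d$ accordingly, and we let $\cI_i$ be the ideal sheaf of $X_i$ in $\fX$.

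Fix a chamber, with components $Y_i\subset X_i$ and vertex stabilizers $K_i\subset G^0$, such that $K_0=K$. The numbering can be chosen so that $Y_0$ is the variety $Y$ of section \ref{section:dl} and $Y\cap X_j=B_j$. Here $V$ is the standard representation of $\GL_n(\bF_q)$ or its dual, according to the normalization of the actions; the choice will not matter.

The complement $\fU\subset\fX$ of all components other than $Y_0,\ldots,Y_d$ is affine. On $\fU$ the ideals $\cI_i$ have generators $z_i$ which define an open immersion into $\Spf\breve\cO\langle z_0,\ldots,z_d\rangle/(z_0\cdots z_d-\varpi)$.
\medskip

\noi (IV) {\it The first covering} (\cite{teitelbaum} for $n=2$, \cite{wang} in general). The first Drinfeld covering $\Sigma\to\Omega$ is a $G^0$-equivariant $\bF_{q^n}^\times$-torsor. Over $C$, its restriction to the tube of $Y^\circ$ is the generic fibre of the \'etale lift of the Deligne--Lusztig covering $\{\Delta_V^{q-1}=1\}\to Y^\circ$.
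\medskip

For a smooth character $\theta:\cO_D^\times\to k^\times$ let $L_\theta$ be the associated local system on $\cZ$. We put
\[
H^j(\pi,\theta)\,=\,H^j(\cZ,\cF_\pi\otimes L_\theta).
\]
There is a Hochschild--Serre spectral sequence
\begin{equation}
\label{hs}
E_2^{rs}=H^r(\cO_D^\times,\cS^s(\pi)\otimes\theta)\,\Longrightarrow\,H^{r+s}(\pi,\theta).
\end{equation}
If $\pi$ is admissible then all its terms are finite-dimensional, by (I) and (\cite{emerton}, Lemma 3.4.4).

\subsection{Kummer bundles}

\begin{df}
\label{df:kummer}
(a) A Kummer bundle with exponents $t=(t_0,\ldots,t_d)\in(\frac1m\bZ)^n$ is a $G^0$-equivariant line bundle $\cN$ on $\fX$ (with continuous action) together with an equivariant isomorphism $\cN^m\cong\bigotimes_i\cI_i^{mt_i}$.
\medskip

\noi (b) It is called separated if for all $i\ne j$ we have $|t_i-t_j|\le n$, and $t_i-t_j\not\equiv a\pmod p$ for all integers $a$ with $|a|<N$.
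\end{df}

Separated bundles can exist only if $p\ge 2N$.

Let $\cN$ be a Kummer bundle. On the generic fibre $\cN^m$ is trivial. The sections $\ell$ of $\cN$ with $\ell^m=1$ form a $\mu_m$-torsor over $\cZ$. Via $\mu_m\subset k^\times$ it gives a $k$-local system of rank one, with local generators $[\ell]$. Since $\bP^d_C$ has no non-trivial finite \'etale covers, this local system is $L_\theta$ for a character $\theta=\theta_\cN$ of $\cO_D^\times$.

Let $\omega_X^\bullet$ be the logarithmic de Rham complex of $X$ over the standard log point. On $\fU$ the sheaf $\omega^1_X$ is generated by the $d\log z_i$, subject to $\sum_id\log z_i=0$. As $m$ is prime to $p$, there is a unique logarithmic connection on $\cN|_X$ that is compatible with the natural connections on the $\cI_i$. After passing to a $\mu_m$-cover of $\fU$ the bundle $\cN$ has a generator $z^t$ with $m$-th power $\prod_iz_i^{mt_i}$, and the connection sends $z^t$ to $z^t\sum_it_i\,d\log z_i$.

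We have $\omega_X^\bullet|_Y=\Omega_Y^\bullet(\log B)$, $\cI_j|_Y=\cO(-B_j)$ for $j\ne 0$, and $\cI_0|_Y\cong\cO(B)$. Therefore
\begin{equation}
\label{restriction}
\cN|_Y\,=\,\sum_j(t_0-t_j)B_j\quad\mbox{in }\Pic(Y)\otimes\bQ,
\end{equation}
and the connection on $\cN|_Y$ has residue $t_j-t_0$ along $B_j$.

\begin{lemma}
\label{lemma:existence}
Assume that $q>2$. Let $\cE$ be a standard line bundle on $Y$ with a $\GL(V)$-equivariant structure. Then there exists a Kummer bundle $\cN$ with a $K$-equivariant isomorphism $\cN|_Y\cong\cE$.
\end{lemma}

\begin{proof}
Kummer bundles are stable under tensor products and inverses. The $\cI_j$ are Kummer bundles, and so is the trivial bundle twisted by $\chi\circ\det$ for a character $\chi$ of $\bF_q^\times$. Two $K$-equivariant structures on a line bundle on $Y$ differ by a smooth character $K\to k^\times$, and any such character has the form $\chi\circ\det$. So it suffices to find $\cN$ with $\cN|_Y\cong\cO(1)(\sum_jb_jB_j)$ for some integers $b_j$, disregarding the action.

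The normalization of $\fX$ in $\Sigma$ is finite over $\fX$. Its structure sheaf decomposes under $\bF_{q^n}^\times$ into reflexive sheaves of rank one. These are invertible since $\fX$ is regular. If $\cN$ is one of them, then multiplication identifies $\cN^m$ with the ideal of a $G^0$-stable divisor supported on $X$. Hence $\cN$ is a Kummer bundle.

By (IV) we can choose $\cN$ so that there is an isomorphism $\cN|_{Y^\circ}\cong\cO(1)$ under which the generator $\varpi^{mt_0}$ of $\cN^m$ corresponds to $\Delta_V^{q-1}$. It extends to an isomorphism $\cN|_Y\cong\cO(1)(\sum_Wb_WB_W)$. Comparing the orders of the two sections along $B_W$ we get $m(t_0-t_j)=q^j-1+mb_W$, where $j=\dim W$. So $b_W$ depends only on $j$.
\end{proof}

\subsection{The cohomology groups $H^\bullet_{\dR}(\pi,\cN)$}
\label{subsection:derham}

Let $\fU_\bullet$ be the \v{C}ech nerve of the covering $\fU\to[\fX/G^0]$, that is
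\[
\fU_r\,=\,\{(x,g_1,\ldots,g_r)\in\fU\times(G^0)^r\mid g_ax\in\fU\mbox{ for all }a\}.
\]
For $g\in G^0$ the intersection $\fU\cap g^{-1}\fU$ is obtained from $\fU$ by inverting the $z_i$ with $g\notin K_i$. It is empty unless $g$ lies in the compact open set $\bigcup_iK_i$. Therefore $\fU_r=\Spf R_r$ is a finite disjoint union of products of an affine open subset of $\fU$ with a profinite set.

We call such a formal scheme over $\fU$, or a finite \'etale cover of one, a {\it chart}. If $\Spf R$ is a chart, then $\oR=R/\varpi$ is ind-\'etale over $k[z_0,\ldots,z_d]/(z_0\cdots z_d)$. The simplicial maps of $\fU_\bullet$ respect the ideals $\cI_i$ and the bundle $\cN$, though not the generators $z_i$.

A smooth representation $\pi$ defines a sheaf on $\fU_\bullet$. It is constant on each $\fU_r$, and its transition maps involve only locally constant functions. We define $H^j_{\dR}(\pi,\cN)$ as the $j$-th cohomology group of
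\[
\Tot\big(\pi\otimes\Gamma(\Spec\oR_\bullet,\omega_X^\bullet\otimes\cN)\big).
\]

\begin{prop}
\label{prop:decomposition}
If the exponents of $\cN$ are pairwise incongruent modulo $p$, then
\[
H^j_{\dR}(\pi,\cN)\,\cong\,\bigoplus_{i=0}^dH^j\big(K_i,\pi\otimes R\Gamma_{\dR}(Y_i,\cN)\big).
\]
Here the $i$-th summand is the smooth $K_i$-equivariant hypercohomology of $\pi\otimes(\omega_X^\bullet\otimes\cN)|_{Y_i}$.
\end{prop}

\begin{proof}
For $J\subseteq\{0,\ldots,d\}$ put $X_J=\bigcap_{i\in J}X_i$. We tensor $\omega_X^\bullet\otimes\cN$ with the exact sequence
\[
0\lra\cO_X\lra\bigoplus_{|J|=1}\cO_{X_J}\lra\bigoplus_{|J|=2}\cO_{X_J}\lra\cdots.
\]
Suppose that $J$ contains two indices $i\ne j$. On a chart, the Lie derivative along $z_i\frac{\partial}{\partial z_i}-z_j\frac{\partial}{\partial z_j}$ is a null-homotopic endomorphism of $(\omega_X^\bullet\otimes\cN)|_{X_J}$. It equals multiplication by $t_i-t_j\ne 0$. So this complex is acyclic on every chart, and only the terms with $|J|=1$ contribute.

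Now $X_i=G^0\times^{K_i}Y_i$. Hence the restriction of $\fU_\bullet$ to $X_i$ is the \v{C}ech nerve of an affine pro-\'etale covering of $[Y_i/K_i]$. By descent for quasi-coherent sheaves it computes the equivariant hypercohomology.
\end{proof}

\section{Crystalline cohomology over $k[u]/(u^N)$}
\label{section:crys}

In this section $\cN$ is a separated Kummer bundle with exponents $t$, and $\pi$ is a smooth representation of $G$. Recall that $p\ge 2N$. We put $S=k[u]/(u^N)$. In any $S$-algebra the ideal generated by $u$ has vanishing $p$-th power. We give it the divided powers $\gamma_j(x)=x^j/j!$ for $j<p$ and $\gamma_j(x)=0$ for $j\ge p$.

\subsection{Definition and local description}

We spell out the affine objects of the big logarithmic crystalline site (cf.\ \cite{kato}, \S 5) in terms of line bundles.

\begin{df}
A thickening of a chart $\Spf R$ consists of
\medskip

\noi (i) an $S$-algebra $A$ with a divided power ideal $J\ni u$, compatible with the divided powers on $S$, and a homomorphism of $k$-algebras $\oR\to A/J$;
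\medskip

\noi (ii) invertible $A$-modules $I_0,\ldots,I_d$ with maps $I_i\to A$, and an isomorphism $\bigotimes_iI_i\cong A$ under which the product of these maps becomes multiplication by $u$;
\medskip

\noi (iii) an identification of the data (ii) modulo $J$ with the pull-back of the maps $\cI_i\to\cO_\fX$ and of the isomorphism $\varpi^{-1}:\bigotimes_i\cI_i\cong\cO_\fX$.
\end{df}

Since $J$ is a nil ideal and $m$ is prime to $p$, the bundle $\cN$ lifts uniquely to an invertible $A$-module $\cN(A)$ with an isomorphism $\cN(A)^m\cong\bigotimes_iI_i^{mt_i}$. We put
\[
\cC(R,\pi)\,=\,R\!\lim_A\,\pi\otimes\cN(A)\,\in\,D^{\ge 0}(S),
\]
where $A$ ranges over the thickenings (of suitably bounded cardinality). Computed with the standard cosimplicial resolution, this complex is strictly functorial in $R$. Idempotents of $\oR$ lift uniquely to $A$, so the transition maps of $\pi$ act as well. We can therefore define
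\[
\cC\,=\,\Tot\,\cC(R_\bullet,\pi).
\]

Put $u=z_0\cdots z_d$ in $k[z]=k[z_0,\ldots,z_d]$, and let $\wR$ be the ind-\'etale lift of $\oR$ to $k[z]/(u^N)$. With $J=(u)$, and with $I_i$ free on a generator mapping to $z_i$, it is a thickening. It is flat, hence free, over $S$. The derivations $z_i\partial/\partial z_i$ extend to commuting operators $\partial_i$ on $\cN(\wR)$, determined by $\partial_i(z^t)=t_iz^t$. The differences $\vartheta_j=\partial_j-\partial_0$ for $1\le j\le d$ are $S$-linear. Let $\bT$ be the kernel of the product map $\mathbb G_m^n\to\mathbb G_m$, and let $\bT^\sharp$ be the divided power envelope of its identity element.

\begin{lemma}
\label{lemma:local}
(a) The $\vartheta_j$ define an action of $\bT^\sharp$ on $\cN(\wR)$, and
\[
\cC(R,\pi)\,\simeq\,\pi\otimes R\Gamma(\bT^\sharp,\cN(\wR))\,\simeq\,\pi\otimes\Kos(\cN(\wR);\vartheta_1,\ldots,\vartheta_d),
\]
where $\Kos$ denotes the Koszul complex in degrees $0,\ldots,d$.
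\medskip

\noi (b) We have $\Ext^j_S(k,\cC)\cong H^j_{\dR}(\pi,\cN)$ for all $j$.
\end{lemma}

\begin{proof}
(a) A morphism of thickenings $\wR\to A$ amounts to a choice of generators of the $I_i$ which lift the $z_i$ and have product $1$. Indeed, such a choice prescribes the images of the $z_i$, and the ring homomorphism then extends uniquely because $\wR$ is ind-\'etale over $k[z]/(u^N)$. These choices exist and form a torsor under $\ker(\bT(A)\to\bT(A/J))$. Thus $\wR$ is weakly initial, and its $(r+1)$-fold coproduct is $\wR\otimes\cO(\bT^\sharp)^{\otimes r}$. The limit is computed by the resulting \v{C}ech--Alexander complex, which is the cochain complex of $\bT^\sharp$ with coefficients in $\pi\otimes\cN(\wR)$. The second isomorphism is the Poincar\'e lemma for divided powers, which says that $\Kos(\cO(\bT^\sharp);\vartheta_1,\ldots,\vartheta_d)$ is a resolution of $k$.

(b) The ring $S$ is self-injective, so free $S$-modules are injective and $R\Hom_S(k,S)\cong k$. By (a) the natural map $\cC(R,\pi)\otimes^L_Sk\to R\Hom_S(k,\cC(R,\pi))$ is therefore an isomorphism. By the \v{C}ech--Alexander complex its source is the limit over the thickenings with $u=0$, that is, the crystalline cohomology of $\oR$ over the log point. This is functorially isomorphic to the de Rham complex (\cite{kato}, Thm.\ 6.4). Finally, $R\Hom_S(k,\cdot)$ commutes with $\Tot$.
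\end{proof}

\subsection{The Gauss--Manin connection}

\begin{prop}
\label{prop:free}
For every $j$ the $S$-module $H^j(\cC)$ is free, of rank $\dim_kH^j_{\dR}(\pi,\cN)$.
\end{prop}

\begin{proof}
We check the hypotheses of Lemma \ref{lemma:A1} of the appendix. Let $S'=S[\vep]$ with $\vep^2=0$, and let $\tau:S\to S'$ be the $k$-algebra map with $\tau(u)=(1+\vep)u$.

Given a thickening $A$ we make $A[\vep]$ into a thickening as follows. The $S$-algebra structure is given by $\tau$. The ideal is $J+\vep A$, with $\gamma_j(x+\vep y)=\gamma_j(x)+\vep y\gamma_{j-1}(x)$; this is compatible with the divided powers on $S$ since $u^p=0$. The modules $I_i$ are extended by scalars, and the trivialization of their product is multiplied by $1-\vep$. As $\cN(A)$ does not depend on that trivialization, we have $\cN(A[\vep])=\cN(A)[\vep]$. Restricting the limit along the functor $A\mapsto A[\vep]$ we obtain maps
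\[
\psi:\cC(R,\pi)\lra\tau_*(\cC(R,\pi)\otimes_SS').
\]
They are functorial in $R$, and they reduce to the identity modulo $\vep$ because $A[\vep]\to A$ is a morphism of thickenings. So they induce a map $\psi$ of the same kind for $\cC$. Let $1+\vep\nabla$ be the induced map on $\Ext^\bullet_S(k,\cdot)$.

Consider a chart and put $M=\cN(\wR)$. For any fixed $i$ there is a morphism of thickenings $\wR\to\wR[\vep]$ which multiplies $z_i$ by $1+\vep$ and fixes the other $z_j$. It commutes with $\bT^\sharp$. Hence $\psi$ is represented on the Koszul complex by $1+\vep\partial_i$, for each $i$.

The operator $\partial_i-t_i$ maps $M$ into $z_iM$ and commutes with multiplication by $z_j$ for $j\ne i$. So $\prod_i(\partial_i-t_i)$ maps $M$ into $uM$. Since $\partial_iu=u(\partial_i+1)$, it follows that $\prod_i(\partial_i-t_i-N+1)$ vanishes on $u^{N-1}M=\Hom_S(k,M)$. Thus
\[
\prod_i(\nabla-t_i-N+1)\,=\,0\quad\mbox{on }\Ext^\bullet_S(k,\cC(R,\pi)).
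\]
By the spectral sequence of the totalization, a power of this operator annihilates $\Ext^j_S(k,\cC)$. As $\cN$ is separated and $N\le p$, no two of the elements $t_i+N-1$ of $k$ differ by one of $1,\ldots,N-1$. The assertion now follows from Lemmas \ref{lemma:A1} and \ref{lemma:local} (b).
\end{proof}

\subsection{Comparison with \'etale cohomology}

Let $\fm$ be the maximal ideal of $\cO_{C^\flat}$. We identify $u$ with an element of $\cO_{C^\flat}$ such that $u^\sharp=\varpi$, and we normalize the valuation by $v(u)=1$. Then $\Lambda=\cO_{C^\flat}/u^N$ is a free $S$-module. Let $\epsilon\in\cO_{C^\flat}$ be a compatible system of primitive $p$-power roots of unity, and put $\kappa=\epsilon-1$. We have $v(\kappa)=ep/(p-1)$.

Put $\theta=\theta_\cN$. On $\cZ$ we consider the subsheaf $\cN^\flat\subset L_\theta\otimes_k\cO^\flat$ whose local sections are the $[\ell]\otimes x$ with
\[
|x^\sharp|\,\le\,\prod_i|z_i|^{t_i},
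\]
where the $z_i$ are local generators of the $\cI_i$. It is an invertible $\cO^{\flat+}$-module. The map $[\ell]\otimes x\mapsto x^\sharp\ell$ identifies $\cN^\flat/u$ with $\cN\otimes\cO^+/\varpi$.

Let $\Spf R$ be a chart and let $U$ be its generic fibre over $C$. Consider the affinoid perfectoid spaces $\Spa(P,P^+)\to U$ for which each ideal $z_iP^+$ has a generator of the form $x^\sharp$. They form a covering sieve. For each of them the ideals $I_i^\flat=\{x\in P^{\flat+}\mid x^\sharp\in z_iP^+\}$ are invertible, with product $uP^{\flat+}$. Since $P^{\flat+}/u=P^+/\varpi$, they make $A=P^{\flat+}/u^N$ into a thickening with $J=(u)$.

The sheaf $\cN^\flat/u^N$ is an $m$-th root of $\prod_i(I_i^\flat)^{mt_i}$ which lifts $\cN$. By the uniqueness of such lifts we get a natural map $\cN(A)\to\Gamma(\Spa(P,P^+),\cN^\flat/u^N)$. Passing to the derived limit over the sieve yields a map
\[
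c_R:\cC(R,\pi)\otimes_S\Lambda\lra R\Gamma(U,\pi\otimes\cN^\flat/u^N).
\]
It does not depend on the generators $z_i$ and is functorial in $R$.

\begin{prop}
\label{prop:cone}
The cohomology of the cone of $c_R$ is annihilated by $\fm\kappa^d$ in the degrees $-1,\ldots,d$, and by $\fm$ in all other degrees.
\end{prop}

\begin{proof}
Both sides commute with direct sums in the vector space $\pi$, because $U$ is quasi-compact and quasi-separated. So we may omit $\pi$. We may also assume that $\cN$ has a generator $z^t$ on the chart, since $c_R$ is a direct summand of the corresponding map for a $\mu_m$-cover.

Adjoin to $R\widehat\otimes\cO_C$ compatible $p$-power roots of the $z_i$ whose products are the roots of $\varpi$ given by $u$, and complete. We obtain a perfectoid ring $R_\infty$ (\cite{ck}, \S 3). Its generic fibre $U_\infty\to U$ is an affinoid perfectoid torsor under $\Gamma=\bZ_p^d$, and it belongs to our sieve. Put
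\[
Q\,=\,\Lambda[z_0^{1/p^\infty},\ldots,z_d^{1/p^\infty}]\big/\big((z_0\cdots z_d)^{1/p^r}-u^{1/p^r}\ \big|\ r\ge 0\big).
\]
Then $R_\infty^\flat/u^N=\wR\otimes_{k[z]}Q$, since both rings are ind-\'etale over $Q$ and they agree modulo $u$. The $j$-th generator $g_j$ of $\Gamma$ multiplies a monomial $z^\alpha$ by $\epsilon^{\alpha_j-\alpha_0}$, and the generator $z^t$ of $\cN^\flat$ by $\epsilon^{t_j-t_0}$. By the almost acyclicity of $\cO^{\flat+}$ on affinoid perfectoid spaces, the map
\[
R\Gamma(\Gamma,\cN(\wR)\otimes_{k[z]}Q)\lra R\Gamma(U,\cN^\flat/u^N)
\]
is an almost isomorphism. Its source is the Koszul complex of the operators $g_j-1$.

We grade $Q$ by the class $\beta\in(\bZ[1/p]/\bZ)^d$ of $(\alpha_j-\alpha_0)_j$. This gives a decomposition
\[
\cN(\wR)\otimes_{k[z]}Q\,=\,\bigoplus_\beta M_\beta,\qquad M_0=\cN(\wR)\otimes_S\Lambda.
\]
Represent $\beta$ by numbers $\beta_j\in[0,1)$. We extend $\vartheta_j$ to $M_\beta$ by the Leibniz rule, letting it act on $z^\alpha$ through the integer $\alpha_j-\alpha_0-\beta_j$. Since $\kappa^p=0$ in $\Lambda$, the operator
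\[
(1+\kappa)^{\vartheta_j}\,=\,\sum_{r<p}\binom{\vartheta_j}{r}\kappa^r
\]
is multiplicative. On $\wR\otimes_S\Lambda$ it agrees with $g_j$, because the two ring homomorphisms agree on the $z_i$ and modulo $u$. Consequently
\[
g_j\,=\,\epsilon^{\beta_j}(1+\kappa)^{\vartheta_j}\quad\mbox{on }M_\beta.
\]

If $\beta_j\ne 0$ then $v(\epsilon^{\beta_j}-1)<v(\kappa)$. So $g_j-1$ is the product of $\epsilon^{\beta_j}-1$ with an automorphism commuting with $\Gamma$. Hence $H^\bullet(\Gamma,M_\beta)$ is annihilated by $\kappa$ for all $\beta\ne 0$. On $M_0$ we have
\[
g_j-1\,=\,\kappa\,w_j\,\vartheta_j,
\]
where $w_j\in 1+\kappa\Lambda[\vartheta_j]$ is a unit.

The morphism of thickenings $\wR\to\cO^{\flat+}(U_\infty)/u^N$ induces a map from the \v{C}ech--Alexander complex to the \v{C}ech complex of $U_\infty\to U$, and this map computes $c_R$. It is given by evaluation of cochains along the homomorphism $\Gamma\to\bT^\sharp(\Lambda)$ which sends $g_j$ to the element with $j$-th coordinate $\epsilon$, zeroth coordinate $\epsilon^{-1}$ and all other coordinates $1$. So, up to the almost isomorphism above, $c_R$ is the restriction map
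\[
R\Gamma(\bT^\sharp,M_0)\lra R\Gamma(\Gamma,M_0)
\]
followed by the inclusion of the summand $\beta=0$.

For any $\bT^\sharp$-module $M$ over $\Lambda$ there is a map $\Kos(M;\vartheta_1,\ldots,\vartheta_d)\to\Kos(M;g_1-1,\ldots,g_d-1)$ which is multiplication by $\prod_{j\in J}\kappa w_j$ on the component indexed by $J\subseteq\{1,\ldots,d\}$. It is functorial in $M$ and induces the inclusion of invariants in degree zero. Applying it to the cobar resolution of $M_0$ shows that it represents the restriction map. It is a composite of $d$ maps, each of which changes one operator. The cone of the $j$-th map is, up to a shift, a Koszul complex having $\kappa w_j$ among its operators, so its cohomology is annihilated by $\kappa$. Hence the cohomology of the cone of the restriction map is annihilated by $\kappa^d$. As source and target lie in the degrees $0,\ldots,d$, the assertion follows.
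\end{proof}

\begin{theorem}
\label{theorem:comparison}
Let $\cN$ be a separated Kummer bundle and let $\pi$ be an admissible representation of $G$. Then for every $j$ we have
\[
\dim_kH^j(\pi,\theta_\cN)\,=\,\dim_kH^j_{\dR}(\pi,\cN)\,=\,\sum_{i=0}^d\dim_kH^j\big(K_i,\pi\otimes R\Gamma_{\dR}(Y_i,\cN)\big).
\]
\end{theorem}

\begin{proof}
The second equality is Prop.\ \ref{prop:decomposition}. For the first, let us say that a map of $\cO_{C^\flat}$-modules has {\it defect} $\le c$ if its kernel and cokernel are annihilated by all elements of valuation $>c$. Defects add up under composition. We construct maps
\[
H^j(\cC)\otimes_S\Lambda\stackrel{\phi_1}{\lra}H^j(\cZ,\cF_\pi\otimes\cN^\flat/u^N)\stackrel{\phi_2}{\lra}H^j(\cZ,\cF_\pi\otimes L_\theta\otimes\cO^{\flat+}/u^N)\stackrel{\phi_3}{\longleftarrow}H^j(\pi,\theta)\otimes_k\Lambda.
\]

The generic fibres of the $\fU_r$ form the \v{C}ech nerve of a v-covering of $\cZ$. We let $\phi_1$ be the map induced by the totalization of the $c_{R_r}$. The spectral sequence for its cone has $d+2$ rows annihilated by $\fm\kappa^d$, and the other rows are annihilated by $\fm$ (Prop.\ \ref{prop:cone}). So $\phi_1$ has defect
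\[
\le\,d(d+2)\,v(\kappa)\,=\,(n^2-1)\frac{ep}{p-1}.
\]

Choose $y_0,y_1\in C^\flat$ with $v(y_0)=\min_it_i$ and $v(y_1)=\max_it_i$. Since $|z_i|\le 1$ and $\prod_i|z_i|=|\varpi|$, we have
\[
y_1(L_\theta\otimes\cO^{\flat+})\,\subseteq\,\cN^\flat\,\subseteq\,y_0(L_\theta\otimes\cO^{\flat+}).
\]
Multiplication by $y_0^{-1}$ defines $\phi_2$, and multiplication by $y_1$ defines a map in the other direction. Both composites are multiplication by $y_1/y_0$. Hence $\phi_2$ has defect $\le n$.

The sheaf $\cO^{\flat+}/u^N$ is a successive extension of copies of $\cO^{\flat+}/u^e=\cO^+/p$, because $e$ divides $N$. Moreover a tensor product over $E$ is a direct summand of the tensor product over $\bF_p$. So by (I) and the Hochschild--Serre spectral sequence the natural map $\phi_3$ is an almost isomorphism.

By Prop.\ \ref{prop:free} the source of $\phi_1$ is a free $\Lambda$-module of rank $\dim_kH^j_{\dR}(\pi,\cN)$. Hence for any $y\in\fm$ the map $y\phi_2\phi_1$ lifts through $\phi_3$. The lift is a map $H^j(\cC)\otimes_S\Lambda\to H^j(\pi,\theta)\otimes_k\Lambda$ of defect at most
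\[
n+(n^2-1)\frac{ep}{p-1}+2v(y).
\]
As $p\ge 2N$, we have $e(n^2-1)<p-1$. So for small $v(y)$ this number is less than $n+e(n^2-1)+1\le N$. Now Lemma \ref{lemma:A2} shows that the two free modules have the same rank.
\end{proof}

\section{Application to Scholze's functor}
\label{section:application}

\begin{theorem}
\label{theorem:main}
Let $\sigma$ be a generic Serre weight.
\medskip

\noi (a) There exist an embedding $E\subset k$ and a smooth character $\theta:\cO_D^\times\to k^\times$ such that for every admissible $E$-representation $\pi$ of $\GL_n(F)$ we have
\[
\dim_E\Hom_K(\sigma,\pi)\,\le\,\dim_kH^{n-1}(\pi,\theta)\,\le\,\sum_{i=0}^{n-1}\dim_kH^{n-1-i}(\cO_D^\times,\cS^i(\pi)\otimes\theta).
\]

\noi (b) If $\pi$ is admissible and contains $\sigma$, then $\cS^i(\pi)\ne 0$ for some $i\le n-1$.
\end{theorem}

\begin{proof}
Part (b) follows from (a), and the second inequality in (a) follows from \eqref{hs}. To prove the first, take an embedding $\bF_q\to E$ for which \eqref{generic} holds. Choose $E\subset k$ so that the composite $\bF_q\to k$ is the natural inclusion.

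Condition \eqref{generic} is unchanged if $\lambda$ is replaced by $(-\lambda_n,\ldots,-\lambda_1)$. So, whether $V$ is the standard representation or its dual, we can write $\sigma^\vee\otimes k=L(\lambda)$ as a representation of $\GL(V)$, with a weight $\lambda$ that satisfies \eqref{generic}.

By Lemma \ref{lemma:existence} there is a Kummer bundle $\cN$ with $\cN|_Y\cong\cE_\lambda$. By \eqref{restriction} the numbers $t_0-t_j$ are the slopes of $\cE_\lambda$. Lemma \ref{lemma:slopes} (b) shows that any two exponents differ by at most $d$. It also shows that for $i\ne j$ the difference $t_i-t_j$ is congruent modulo $p$ to $\pm(\lambda_a-\lambda_b+b-a)$ for some $a<b$. Hence $\cN$ is separated. We put $\theta=\theta_\cN$.

The connection on $\cN|_Y$ is $K$-invariant, and its residues $t_j-t_0$ are non-zero in $k$. So Prop.\ \ref{prop:forms} applies. It shows that the composite
\[
(\pi\otimes L(\lambda))^K\lra\big(\pi\otimes H^0(Y,\omega\otimes\cN)\big)^K\lra H^d\big(K,\pi\otimes R\Gamma_{\dR}(Y,\cN)\big)\lra\pi\otimes H^d_{\dR}(Y,\cN)
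\]
is injective. Here the second map comes from the inclusion of the top degree term into the de Rham complex, and the third forgets the action of $K$. The first group is $\Hom_K(\sigma,\pi)\otimes k$. By Theorem \ref{theorem:comparison} the dimension of the third group is at most $\dim_kH^d(\pi,\theta)$.
\end{proof}

\begin{corollary}
(a) Let $\pi$ be an irreducible admissible supersingular representation, or a principal series representation, of $\GL_n(F)$. If one of its Serre weights is generic, then $R\Gamma(\bP^{n-1}_C,\cF_\pi)\ne 0$.
\medskip

\noi (b) Let $n=2$ and let $\pi$ be admissible with $\pi^{\SL_2(F)}=0$. For $\sigma$ and $\theta$ as in Theorem \ref{theorem:main} we have
\[
\dim_k\Hom_{\cO_D^\times}(\theta^{-1},\cS^1(\pi)\otimes k)\,\ge\,\dim_E\Hom_K(\sigma,\pi).
\]
\end{corollary}

\begin{proof}
Part (a) is a special case of the theorem. In case (b) we have $\cS^0(\pi)=0$ by (\cite{scholze}, Prop.\ 4.7), so only the term $i=1$ of the sum remains.
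\end{proof}

\begin{remark}
\label{remark:density}
\rm Let $q=p^f$. Up to a twist, Serre weights correspond to tuples $(a_1,\ldots,a_d)$ with $0\le a_i\le q-1$. Condition \eqref{generic} depends only on the last $p$-adic digits of the $a_i$, and it excludes $2N-1$ residue classes for each of the $\binom n2$ pairs $i<j$. By Steinberg's tensor product theorem a change of the embedding $\bF_q\to E$ permutes the $f$ digits cyclically. So the proportion of non-generic weights is at most $\big(\binom n2(2N-1)/p\big)^f\le(n^2N/p)^f$. \hfill$\Box$
\end{remark}

\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}
\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

We prove here the two algebraic statements used in section \ref{section:crys}.

\paragraph{Complexes with a logarithmic connection} Let $S=k[u]/(u^N)$ and $S'=S[\vep]$, and let $\tau:S\to S'$ be given by $\tau(u)=(1+\vep)u$. Let $\cC\in D^+(S)$, and let $\psi:\cC\to\tau_*(\cC\otimes_SS')$ be a morphism in $D(S)$ that reduces to the identity modulo $\vep$. Since $\tau(u)$ and $u$ generate the same ideal of $S'$, the morphism $\psi$ induces maps $1+\vep\nabla:\Ext^j_S(k,\cC)\to\Ext^j_S(k,\cC)[\vep]$.

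\begin{lemma}
\label{lemma:A1}
Let $\Xi\subset k$ be a finite set with $\Xi\cap(\Xi+a)=\emptyset$ for $0<a<N$. Suppose that each $\Ext^j_S(k,\cC)$ is annihilated by a power of $\prod_{s\in\Xi}(\nabla-s)$. Then $H^j(\cC)$ is a free $S$-module of rank $\dim_k\Ext^j_S(k,\cC)$ for every $j$.
\end{lemma}

\begin{proof}
The injective $S$-modules are the free ones. Let $(M,\delta)$ be a minimal injective resolution of $\cC$. Then $\delta(M)\subseteq uM$ and $\Ext^j_S(k,\cC)=u^{N-1}M^j$. We have to show that $\delta=0$.

The complex $\tau_*M[\vep]$ is bounded below and consists of free $S$-modules. So $\psi$ is represented by a map of complexes $\psi_0+\vep\psi_1$. The map $\psi_0$ is homotopic to the identity. Hence it is the identity modulo $u$, and it is invertible. The $k$-linear map $\psi_0^{-1}\psi_1$ extends $\nabla$ to $M$, commutes with $\delta$, and satisfies $\nabla u=u(\nabla+1)$. It follows that $u^aM^j/u^{a+1}M^j$ is a sum of generalized eigenspaces of $\nabla$, with eigenvalues in $\Xi+a-(N-1)$.

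Suppose that $\delta(M)\subseteq u^aM$ with $0<a<N$. The induced map $M^j/uM^j\to u^aM^{j+1}/u^{a+1}M^{j+1}$ commutes with $\nabla$, and its source and target have no common eigenvalue. So it vanishes, that is, $\delta(M)\subseteq u^{a+1}M$. By induction $\delta=0$.
\end{proof}

\paragraph{Free modules over a truncated valuation ring} Let $\Lambda=\cO_{C^\flat}/u^N$.

\begin{lemma}
\label{lemma:A2}
Let $\phi:M\to M'$ be a map of free $\Lambda$-modules, where $M'$ has finite rank $r$. If the kernel and the cokernel of $\phi$ are annihilated by a non-zero element of $\Lambda$, then $M$ has rank $r$.
\end{lemma}

\begin{proof}
Suppose that $M$ has rank greater than $r$. Restrict $\phi$ to a free summand of rank $r+1$ and lift it to a matrix over the valuation ring $\cO_{C^\flat}$. The kernel of this matrix contains a primitive vector. Its reduction lies in the kernel of $\phi$ and has trivial annihilator, which is impossible. If $M$ has rank less than $r$, the same argument applied to the transposed matrix gives a surjection from the cokernel of $\phi$ onto $\Lambda$, which is impossible as well.
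\end{proof}

\end{document}
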